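\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}[defin]{Remark}
\newtheorem{reminder}[defin]{Reminder}
\newtheorem*{notation*}{Notation}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\RG}{\mathrm{R}\Gamma_{\cdh}}
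\newcommand{\Lc}{\mathrm{L}_{\cdh}}
\newcommand{\skp}[1]{\langle #1\rangle}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\NK}{NK}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\NTC}{NTC}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title[Almost Local Uniformisation]{Almost Local Uniformisation and the Cohomology of Zariski-Riemann Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove local uniformisation of real valuations up to an arbitrarily small error, in every dimension and characteristic and without extending the function field. We deduce the K\"unneth formula for the cdh-cohomology of differential forms on singular varieties in characteristic $p$, homotopy invariance of the K-theory of products of Zariski-Riemann spaces, and almost finiteness of the analytic cohomology of $\O^+/\pi$ on smooth proper varieties over an algebraically closed non-archimedean field.
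\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

When no resolution of singularities is at hand, the limit of all modifications of a scheme can often take its place. Flattening makes this Zariski-Riemann space behave like a \emph{regular} scheme. In this way Kerz-Strunk-Tamme \cite{KST} and, for admissible Zariski-Riemann spaces $\skp{X}_U$, Dahlhausen \cite{Dah} compare its K-theory with G-theory and prove homotopy invariance. But a resolution over a perfect field is also \emph{smooth and of finite type}, and one needs this in order to form products or to bound cohomology. For the Zariski-Riemann space the corresponding property is local uniformisation. We prove it here up to an arbitrarily small error, and we show that for several purposes the error is harmless.

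Let $k$ be a field with a real valuation, possibly trivial, and valuation ring $k^\circ$. Let $K/k$ be a finitely generated extension of transcendence degree $d$, with a valuation $v\colon K^\times\to\R$ extending that of $k$ and with valuation ring $V$. A \emph{model} of $V$ is a finitely generated $k^\circ$-subalgebra $B\subset V$ with fraction field $K$. Its singularity at the centre of $v$ is measured by the value of the Jacobian ideal,
\[
\delta(B):=\min\{v(f)\mid f\in\Fitt_d(\Omega_{B/k^\circ})\}.
\]
This number is zero precisely when $B$ is smooth at the centre. Our main result is Theorem~\ref{main}:

\begin{thmA}
Assume that $k$ is algebraically closed, or that $k$ is infinite, perfect, and trivially valued. Then for every $\epsilon>0$, every model of $V$ is contained in a model $B$ with $\delta(B)<\epsilon$.
\end{thmA}

For trivially valued $k$ this says that, by blowing up a variety, one can make the value of its Jacobian ideal at a given real valuation as small as one likes. The same assertion with $\delta(B)=0$ is local uniformisation, for which real valuations are the essential case \cite{NSp}. We draw three consequences, see Theorem~\ref{kuenneth}, Theorem~\ref{k-regular} with Corollary~\ref{zr-products}, and Theorem~\ref{finiteness}. The first two contain no error term.

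\begin{thmB}
Let $k$ be a perfect field of characteristic $p>0$.
\begin{enumerate}
\item For all $k$-schemes $X$ and $Y$ of finite type and all $n\geq0$ we have
\[
\bigoplus_{i+j=n}\RG(X,\Omega^i)\otimes_k\RG(Y,\Omega^j)\simeq\RG(X\times Y,\Omega^n).
\]
\item Every finite tensor product over $k$ of valuation rings is K-regular. For reduced separated $k$-schemes $X_i$ of finite type with smooth dense open subschemes $U_i$, the K-theory of $\skp{X_1}_{U_1}\times\dots\times\skp{X_n}_{U_n}$ is homotopy invariant.
\end{enumerate}
Now let $k$ be a complete algebraically closed non-archimedean field of any characteristic, with pseudo-uniformiser $\pi$.
\begin{enumerate}[resume]
\item For a smooth proper $k$-variety $X$, the $k^\circ$-modules $\Ho^i(X^\ad,\O^+/\pi)$, computed in the analytic topology, are almost finitely generated.
\end{enumerate}
\end{thmB}

Local uniformisation is due to Zariski \cite{Zar} in characteristic zero, to Cossart-Piltant \cite{CP} in dimension three, and to Knaf-Kuhlmann \cite{KK05} for Abhyankar valuations. For arbitrary valuations it is known after a finite extension of the function field, by de~Jong \cite{dJ}, Knaf-Kuhlmann \cite{KK09}, and Temkin \cite{Tem13,Tem17}. The degree of that extension may be divisible by $p$, so one cannot descend statements like Theorem~B by a trace. A general resolution theorem is announced in the preprint \cite{Tian}, which we have neither checked nor used. The invariant $\delta$ is N\'eron's measure for the defect of smoothness \cite[3.3]{BLR}. The main input for Theorem~A is the torsion-freeness of $\Omega_{V/k^\circ}$, proved by Gabber-Ramero, and our treatment of finite extensions rests on their almost finiteness argument \cite[ch.~6]{GR}. The difficult transcendental extensions are handled by translating a model that belongs to another valuation (Lemma~\ref{translation}).

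In characteristic zero, part (i) of Theorem~B is the K\"unneth formula for the Du~Bois complex. In characteristic $p$, cdh-differential forms were studied in cohomological degree zero by Huber-Kelly \cite{HK}, and Ertl-Shiho-Sprang \cite{ESS} use the cdh-topology to construct integral $p$-adic cohomology, assuming resolution of singularities. For a single factor, (ii) is due to Kelly-Morrow \cite{KM}, Kerz-Strunk-Tamme \cite{KSTv}, and Dahlhausen \cite{Dah}. Their proofs use coherence, which is not available for products. Concerning (iii), Bartenwerfer \cite{Bar} bounded the exponent of the torsion in the cohomology of $\O^+$, and Merici-R\"ulling-Saito \cite{MRS} construct invariant lattices in the cohomology of $\O$. For the \'etale topology, almost finiteness is a theorem of Scholze \cite{Sch}.

We do not obtain $\delta(B)=0$ in general. Nor do we prove that the groups in (i) are finite-dimensional for proper $X$.

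\medskip\noindent\textbf{Notation.}
Valuations are written additively, and fields count as valuation rings. We write $\K$ for non-connective K-theory and $\NK(R)$ for the cofibre of $\K(R)\to\K(R[t])$. A ring $R$ is \emph{K-regular} if $\K(R)\simeq\K(R[t_1,\dots,t_m])$ for all $m$. The facts that we use about the cdh-topology are stated in the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Models of valued function fields}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation*}
Throughout this section $k$ is as in Theorem~A, so that its residue field $\tilde k$ is infinite. Differentials are taken over $k^\circ$. A \emph{valued function field} is a finitely generated extension $K/k$ with a real valuation $v$ extending that of $k$. If $K'/K$ is an extension of valued function fields, then $V\subset V'$ denote the valuation rings.
\end{notation*}

Finitely generated torsion-free algebras over a valuation ring are finitely presented \cite[Tag~053E]{Stacks}. A finitely presented $V$-module has the form $V^r\oplus\bigoplus_iV/a_i$ with $a_i\neq0$, and we call $\sum_iv(a_i)$ the \emph{length} of its torsion. This length is additive on finitely presented torsion modules. For a model $B$, the number $\delta(B)$ is the length of the torsion of $\Omega_B\otimes_BV$. It does not change if we invert in $B$ a unit of $V$. We use throughout that
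\begin{equation}\label{GR}
\Omega_V\text{ is a torsion-free $V$-module,}
\end{equation}
see \cite[6.5.20, 6.5.21]{GR}.

\begin{defin}
A valued function field $K$ is \textbf{almost uniformisable} if for every $\epsilon>0$ every finite subset of $V$ is contained in a model $B$ with $\delta(B)<\epsilon$.
\end{defin}

\begin{lemma}\label{ascent}
Let $K'/K$ be an extension of valued function fields with $K$ almost uniformisable. Assume that for every finite set $\Sigma\subset V'$ and every $\epsilon>0$ there are a subalgebra $C=V[y_1,\dots,y_m]\subset V'$ with fraction field $K'$ and a non-zero $e\in V'$ such that
\begin{enumerate}
\item $\Sigma$ lies in the local ring of $C$ at the centre of $V'$, and
\item $e$ kills the torsion of $\Omega_C\otimes_CV'$, and $m\,v(e)<\epsilon$.
\end{enumerate}
Then $K'$ is almost uniformisable.
\end{lemma}
\begin{proof}
Let $g_1,\dots,g_s$ generate the relations among the $y_i$ over $V$. Then $\Omega_C\otimes_CV'=L/N$, where
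\[
L=(\Omega_V\otimes_VV')\oplus V'^m
\]
and $N$ is spanned by the $dg_i$. The module $L$ is torsion-free by \eqref{GR}. The rank of $N$ is $m-\operatorname{trdeg}(K'/K)\leq m$.

Write each element of $\Sigma$ as a quotient of two polynomials in $y$ over $V$, the denominator being a unit of $V'$. Choose a model $B$ of $V$ with $\delta(B)<\epsilon$ which contains the coefficients of these polynomials and of the $g_i$. Then $B'=B[y_1,\dots,y_m]$ is a model of $V'$, and it contains $\Sigma$ after inverting a unit of $V'$. It suffices to show that $\delta(B')<2\epsilon$.

Put $M=(\Omega_B\otimes_BV')\oplus V'^m$ and let $N_0\subset M$ be spanned by the $dg_i$. The map $M\to L$ is bijective over $K'$. Hence its kernel is the torsion of $M$, which has length $\delta(B)$, and its image $\bar M$ is free. We get an exact sequence
\[
M_{\mathrm{tors}}\longrightarrow M/N_0\longrightarrow\bar M/N\longrightarrow0.
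\]
The torsion of $\bar M/N$ is a sum of at most $m$ cyclic modules, by the theory of elementary divisors. It is killed by $e$, since it embeds into $L/N$. So the torsion of $M/N_0$ has length at most $\delta(B)+m\,v(e)$. Finally, the surjection $M/N_0\to\Omega_{B'}\otimes_{B'}V'$ is bijective over $K'$, hence surjective on torsion submodules.
\end{proof}

\begin{lemma}\label{finite}
A finite separable extension $K'$ of an almost uniformisable field $K$ is almost uniformisable.
\end{lemma}
\begin{proof}
Let $n=[K':K]$ and let $\tilde V$ be the integral closure of $V$ in $K'$, so that $V'$ is a localisation of $\tilde V$. Call a finite $V$-subalgebra of $\tilde V$ with fraction field $K'$ an \emph{order}. Orders are free of rank $n$. Choose an order $C_0$ satisfying condition (i) of Lemma~\ref{ascent}.

We claim that there are an order $C\supset C_0$ and an $e\in V$ with $n\,v(e)<\epsilon/2$ and $e\tilde V\subset C$, cf.\ \cite[6.3]{GR}. By separability, $\tilde V$ lies in the dual lattice of $C_0$ for the trace form. If $V$ is noetherian, take $C=\tilde V$ and $e=1$. Otherwise the value group is dense, and we choose $e$ with $0<n\,v(e)<\epsilon/2$. The lengths of the modules $C/C_0$ are bounded. Choose $C$ whose length differs from their supremum by less than $v(e)$. For $z\in\tilde V$ the module $C[z]/C$ then has length less than $v(e)$, so that $ez\in C$.

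Now define
\[
\partial\colon\tilde V\longrightarrow\Omega_C\otimes_CV',\qquad\partial(z)=e\,d(ez)-ez\,de.
\]
Differentiating the identity $e\cdot(ezw)=(ez)(ew)$ in $C$ gives $\partial(zw)=z\,\partial(w)+w\,\partial(z)$. For $z\in C$ we have $\partial(z)=e^2dz$. Thus multiplication by $e^2$ on $\Omega_C\otimes_CV'$ factors through $\Omega_{\tilde V}\otimes_{\tilde V}V'=\Omega_{V'}$, which is torsion-free by \eqref{GR}. Lemma~\ref{ascent} applies, with a basis of $C$ as the $y_i$ and with $e^2$ in place of $e$.
\end{proof}

It remains to treat $K'=K(z)$ with $z$ transcendental. We write $\Gamma=v(K^\times)$.

\begin{lemma}\label{noetherian}
If $K$ is almost uniformisable and $V$ is noetherian, then $K'=K(z)$ is almost uniformisable.
\end{lemma}
\begin{proof}
In this case $k$ is trivially valued. The ring $V'$ dominates a local ring of $\mathbf P^1_V$, which is regular of dimension at most two. If the dimension is at most one, then this local ring is $V'$. Otherwise $V'$ is the union of its iterated quadratic transforms \cite[Lemma~12]{Abh}. In both cases $V'$ is an increasing union of regular local rings which are essentially of finite type over $V$ and have fraction field $K'$. By Popescu's theorem \cite{Pop} these are filtered colimits of smooth $k$-algebras, so their modules of differentials are flat. Apply Lemma~\ref{ascent} with $e=1$.
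\end{proof}

\begin{lemma}\label{abhyankar}
Let $K$ be almost uniformisable with $\Gamma$ dense in $\R$. Assume that $K'=K(z)$ contains an element $w$ such that either $v(w)=0$ and the residue of $w$ is transcendental over the residue field of $K$, or $v(w)\in\R\setminus\Q\Gamma$. Then $K'$ is almost uniformisable.
\end{lemma}
\begin{proof}
If $dw/dz=0$, replace $w$ by $w+cz$ with $c\in K^\times$ of large value. Then $K'/K(w)$ is finite and separable, and by Lemma~\ref{finite} we may assume $K'=K(w)$. In both cases $v(\sum_jc_jw^j)=\min_jv(c_jw^j)$ for $c_j\in K$.

In the first case $V'$ is a localisation of $C=V[w]$, and Lemma~\ref{ascent} applies with $e=1$.

In the second case choose $a,b\in K$ with $v(a)<v(w)<v(b)$ and put
\[
C=V[w/a,\,b/w]\cong V[y_1,y_2]/(y_1y_2-b/a).
\]
Every non-zero element of $V'$ is a monomial $cw^j$ of non-negative value times a quotient of two expressions of the form $1+(\text{monomials of positive value})$. A given monomial of non-negative value lies in $C$ once $v(a)$ and $v(b)$ are close to $v(w)$. This yields condition (i) of Lemma~\ref{ascent}. The module $\Omega_C\otimes_CV'$ is the quotient of the torsion-free module $(\Omega_V\otimes_VV')\oplus V'dy_1\oplus V'dy_2$ by the single relation $y_2\,dy_1+y_1\,dy_2-d(b/a)$. Looking at the coefficient of $dy_1$, we see that its torsion is killed by $y_2$. The value of $y_2$ is as small as we like.
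\end{proof}

\begin{lemma}\label{translation}
If $K$ is almost uniformisable and $\Gamma$ is dense in $\R$, then $K'=K(z)$ is almost uniformisable.
\end{lemma}
\begin{proof}
Extend $v$ to $\bar K(z)$. Suppose first that $v(z-\alpha)$, for $\alpha\in\bar K$, attains a maximum at $\alpha_0$. Then either $v(z-\alpha_0)\notin\Q\Gamma$, or some $\bar K$-multiple of $z-\alpha_0$ is a unit with transcendental residue. As $\bar K(z)/K(z)$ is algebraic, Lemma~\ref{abhyankar} applies. So assume that there is no maximum.

Let $\epsilon>0$ and let $\Sigma\subset V'\setminus\{0\}$ be finite. Write each $f\in\Sigma$ as $P_f/Q_f$ with $P_f,Q_f\in K[z]$. There are $\beta\in\bar K$ and $r\in K$ with
\[
v(z-\alpha)<v(r)<v(z-\beta)
\]
for every root $\alpha$ of any $P_f$ or $Q_f$. Let $v_r$ be the Gauss valuation of $\bar K(z)$ in the variable $(z-\beta)/r$. Then
\[
v_r(z-\alpha)=\min\{v(r),v(\beta-\alpha)\}=\min\{v(r),v(z-\alpha)\}\qquad\text{for all }\alpha\in\bar K.
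\]
In particular $v_r(f)=v(f)\geq0$ for $f\in\Sigma$. For $P\in\{P_f,Q_f\}$ we have
\[
\frac{P(z-rT)}{P(z)}=\prod_{\alpha}\Bigl(1-\frac{rT}{z-\alpha}\Bigr)=1+\sum_{j\geq1}u_{P,j}T^j,
\]
where $u_{P,j}\in K(z)$ and $v_r(u_{P,j})>0$. By Lemma~\ref{abhyankar} the valued field $(K(z),v_r)$ is almost uniformisable. Choose a model $B$ for $v_r$ which contains $\Sigma$ and all $u_{P,j}$, and whose Jacobian ideal contains an element $\Delta$ with $v_r(\Delta)<\epsilon$.

Let $\Theta\subset k^\circ$ be an infinite set of elements with distinct residues. For $c\in\Theta$ let $\tau_c$ be the $K$-automorphism $z\mapsto z+rc$ of $K(z)$. For a given $\alpha\in\bar K$ we have $v(z-\alpha+rc)=\min\{v(r),v(z-\alpha)\}$, with at most one exception $c\in\Theta$. Hence every $g\in K(z)$ satisfies
\[
v(\tau_cg)=v_r(g)\qquad\text{for all but finitely many }c\in\Theta.
\]
Choose $c$ such that this holds for a finite set of generators of $B$, for $\Delta$, and for all $u_{P,j}$. Then $\tau_c(B)$ is a model of $V'$ with $\delta(\tau_c(B))<\epsilon$. Setting $T=c$ above and applying $\tau_c$ gives
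\[
f=\tau_c(f)\cdot\frac{1+\sum_j\tau_c(u_{P_f,j})\,c^j}{1+\sum_j\tau_c(u_{Q_f,j})\,c^j}\qquad\text{for }f\in\Sigma.
\]
The denominators are units of $V'$. Inverting them in $\tau_c(B)$ yields the required model.
\end{proof}

\begin{thm}\label{main}
Every valued function field is almost uniformisable.
\end{thm}
\begin{proof}
This is clear for $K=k$. Since $k$ is perfect, every $K$ has a separating transcendence basis. Apply Lemma~\ref{noetherian} or Lemma~\ref{translation} to each of its elements, and then Lemma~\ref{finite}.
\end{proof}

The applications use the theorem through the following lemma.

\begin{lemma}\label{projection}
Let $B$ be a model of $V$ and $d=\operatorname{trdeg}(K/k)$. There are a polynomial subring $S=k^\circ[x_1,\dots,x_d]\subset B$ and an element $\theta=\sum_la_l\otimes b_l\in B\otimes_SB$ such that
\begin{enumerate}
\item $B\otimes_{k^\circ}\tilde k$ is finite over $S\otimes_{k^\circ}\tilde k$,
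\item $\theta$ annihilates the kernel of the multiplication $B\otimes_SB\to B$, and
\item $\Delta:=\sum_la_lb_l$ has value $\delta(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $B=k^\circ[y_1,\dots,y_n]$. There are relations $g_1,\dots,g_{n-d}$ among the $y_i$ whose Jacobian matrix has a maximal minor of value $\delta(B)$. For a $d\times n$-matrix $c$ over $k^\circ$ put $x=cy$, and let $\Delta(c)$ be the Jacobian determinant of $(g,cy)$. This is a polynomial in the entries of $c$ whose coefficients are those maximal minors, up to sign. If the reduction of $c$ is sufficiently general, then $v(\Delta(c))=\delta(B)$, and (i) holds by Noether normalisation. The $x_i$ are algebraically independent since $\Delta(c)\neq0$.

Let $h_1,\dots,h_n$ be the relations $g$ and $cy-x$, viewed in a polynomial ring over $S$. Write $h_i(y)-h_i(y')=\sum_jm_{ij}\cdot(y_j-y'_j)$ and let $\theta$ be the image of $\det(m_{ij})$. Then (ii) is Cramer's rule, and $\Delta=\Delta(c)$.
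\end{proof}

\begin{remark}\label{trace}
By (ii), $\Delta$ kills $\Omega_{B/S}$. Let $S\to F$ be a map to a field and let $E$ be a finite \'etale $F$-algebra which is a localisation of $B\otimes_SF$. Again by (ii), the image of $\theta$ in $E\otimes_FE$ is $\Delta$ times the separability idempotent. Therefore
\[
\Delta z=\sum_la_l\Tr_{E/F}(b_lz)\qquad\text{for all }z\in E.
\]
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Differential forms on products of Zariski-Riemann spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation*}
In this section and the next one, $k$ is a trivially valued perfect field of characteristic $p>0$. All rings are $k$-algebras, and unadorned tensor products are over $k$. We put $\Hdg(X)=\bigoplus_j\RG(X,\Omega^j)$, graded by $j$.
\end{notation*}

\begin{defin}
For a ring $R$ let $D^j(R)$ be the cone of $\Omega^j_R\to\RG(R,\Omega^j)$. We call $R$ \textbf{acyclic} if $D^j(R)=0$ for all $j$.
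\end{defin}

The functors $D^j$ commute with filtered colimits, localisations, and algebraic extensions of $k$ (Reminder~\ref{cdh}). If $R$ is a domain and $\Omega^j_R$ is flat, then $\Ho^{-1}(D^j(R))=0$, as one sees by restricting to the generic point.

\begin{lemma}\label{devissage}
Let $R$ be a ring and let $V$ be a valuation ring of finite rank, with maximal ideal $\m$ and residue field $\kappa$.
\begin{enumerate}
\item For a prime $\p$ of $V$ and $f\notin\p$, the map $D^j(V\otimes R)\to D^j(V/\p\otimes R)$ induces an equivalence on the cones of multiplication by $f$.
\item If $V$ has rank one and is not discrete, then $D^j(V\otimes R)\otimes^{\mathrm L}_V\kappa\simeq D^j(\kappa\otimes R)$.
\item If $V\otimes R$ is acyclic whenever $V$ is the valuation ring of a valued function field, then it is acyclic for every valuation ring $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (i) and (ii) for $\Omega^j$ and for $\RG(-,\Omega^j)$ separately. For the latter we are comparing two cdh-sheaves on $V$-schemes, so we may replace $V\otimes R$ by a henselian valuation ring $U$ over $V$. The statement for $\Omega^j$ follows from the same computation with $U=V$, since $\Omega^*_{V\otimes R}=\Omega^*_V\otimes\Omega^*_R$.

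(i) Let $\q$ be the radical of $\p U$. We must show that $\Omega^j_U\to\Omega^j_{U/\q}$ is an equivalence modulo $f$. This is clear if $f$ is a unit in $U$. It is also clear if $f=0$ in $U$, because $\p\subset fV$. Otherwise $\q\subset\bigcap_nf^nU$, so that $f\notin\q$ and $\q=f\q$. The kernel of $\Omega^*_U\to\Omega^*_{U/\q}$ is generated by $\q$ and $d\q$. Hence it is $f$-divisible, and it is torsion-free by Reminder~\ref{valuation}.

(ii) We have $\m=\m^2$, hence $\kappa\otimes^{\mathrm L}_V\kappa=\kappa$. This settles the case $\m U=0$. Otherwise $\Omega^j_U$ is flat over $V$. The ideal $\m U$ is radical since the value group of $V$ is dense, and $d(\m U)\subset\m\,\Omega^1_U$. So $\Omega^j_U\otimes^{\mathrm L}_V\kappa=\Omega^j_{U/\m U}=\RG(U/\m U,\Omega^j)$.

(iii) Passing to filtered colimits gives the claim in rank at most one. If $V$ has finite rank at least two, let $\p$ be the largest non-maximal prime and let $f\in\m\setminus\p$. Then $D^j(V\otimes R)$ vanishes after inverting $f$ by induction on the rank, and it vanishes modulo $f$ by (i). Finally, every valuation ring is a filtered union of valuation rings of finite rank.
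\end{proof}

\begin{prop}\label{polynomial}
For every valuation ring $W$ and every $d\geq0$ the ring $W[x_1,\dots,x_d]$ is acyclic.
\end{prop}
\begin{proof}
We first treat $R=W[t]$. By Lemma~\ref{devissage}~(iii) we may assume that $W$ is the valuation ring of a valued function field $K$.

We claim that $\Omega^j_R\to\Ho^0_\cdh(R,\Omega^j)$ is bijective. Only surjectivity needs proof. Let $\omega$ be a section. Its generic value lies in $\Omega^j_U$ for every valuation ring $U\supset R$ of $K(t)$, as this can be checked after the faithfully flat extension $U\to U^h$. We have $\Omega^j_R=M[t]$ for a flat $W$-module $M$. The local rings of $K[t]$ show that the generic value lies in $M_K[t]$. The Gauss valuation shows that its class in $(M_K/M)[t]$ is killed by a polynomial of unit content, so this class is zero. After subtracting an element of $\Omega^j_R$ we may thus assume that $\omega$ vanishes generically.

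Every $y\in\Spec(R)$ is the centre of a valuation of $K(t)$ with residue field $\kappa(y)$. Indeed, on the generic fibre one takes the local ring, and on the special fibre the composite of the Gauss valuation with the local ring of the fibre at $y$. By torsion-freeness, $\omega$ vanishes on the henselisation of this valuation ring, hence on $\kappa(y)$. By torsion-freeness again, $\omega$ vanishes on every henselian valuation ring over $R$. This proves the claim.

The ring $R$ is K-regular (Reminder~\ref{valuation}), so $\HH(R)\simeq\Lc\HH(R)$ by Proposition~\ref{criterion}. The spectral sequence \eqref{ss} therefore reads
\[
\Ho^i_\cdh(R,\Omega^j)\Longrightarrow\HH_{j-i}(R)=\Omega^{j-i}_R.
\]
It is concentrated in the range $0\leq i\leq2$, because $R$ has valuative dimension at most two. The edge map to the column $i=0$ is bijective by the claim. So all differentials vanish, and so do all terms with $i>0$. Thus $W[t]$ is acyclic, and so is its retract $W$.

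Checking on henselian valuation rings, we conclude that $\Hdg(Y)\otimes\Omega^*_{k[t]}\simeq\Hdg(Y\times\A^1)$ for every affine $k$-scheme $Y$. The proposition follows by induction on $d$.
\end{proof}

The next statement is a version of the classical fact that the different annihilates cohomology, cf.\ \cite{Bar}. What matters is that the exponent does not depend on the model.

\begin{prop}\label{annihilation}
Assume that $k$ is algebraically closed. For every $j$ there is an integer $c(j)$ with the following property. For $B$ and $\Delta$ as in Lemma~\ref{projection} and every valuation ring $W$, the element $\Delta^{c(j)}$ kills $\Ho^i(D^j(B\otimes W))$ for all $i\geq0$.
\end{prop}
\begin{proof}
Here $B$ is a domain which is finite over the polynomial ring $S$. The algebra $B[1/\Delta]$ is unramified over the normal ring $S$, hence \'etale. The trace of the fraction fields restricts to a map $\Tr\colon B\to S$, and by Remark~\ref{trace} we have $\Delta b=\sum_la_l\Tr(b_lb)$ for $b\in B$.

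We work on the cdh-site of $S\otimes W$ and write $q\colon\Spec(B\otimes W)\to\Spec(S\otimes W)$. By the formula just stated, multiplication by $\Delta$ on the sheaf $B\otimes_S\Omega^j$ factors through a finite sum of copies of $\Omega^j$. By Proposition~\ref{polynomial}, $\Delta$ therefore kills the higher cohomology of this sheaf, and it multiplies its global sections into the image of $B\otimes_S\Omega^j_{S\otimes W}$.

On the cdh-site of $B\otimes W$ let $\mathcal F$ be the quotient of $\Omega^j$ by the kernel of $\Delta$. Its stalk at a henselian valuation ring $U'$ is $\Omega^j_{U'}$ if $\Delta\neq0$ in $U'$, and zero otherwise. Since the kernel of $\Omega^j\to\mathcal F$ is killed by $\Delta$, it suffices to prove the following:
\begin{enumerate}[label=(\alph*)]
\item $\mathrm R^iq_*\mathcal F=0$ for $i>0$;
\item the cokernel of $\varphi\colon B\otimes_S\Omega^j\to q_*\mathcal F$ is killed by $\Delta^{3j+1}$;
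\item the kernel of $\varphi$ is killed by $\Delta^2$.
\end{enumerate}
We check this at a henselian valuation ring $U$ over $S\otimes W$, with fraction field $F$. Put $B_U=B\otimes_SU$ and $E=(B\otimes_SF)[1/\Delta]$. Then $E$ is finite \'etale over $F$, and the integral closure $\tilde U$ of $U$ in $E$ is a finite product of henselian valuation rings.

(a) The ring $B_U[1/\Delta]$ is \'etale over $U$, hence integrally closed in $E$. So the integral map $B_U\to\tilde U$ is bijective after inverting $\Delta$. It is a filtered colimit of finite and finitely presented maps with this property. The sheaf $\mathcal F$ vanishes over $\{\Delta=0\}$. Descent for abstract blow-ups gives $\RG(B_U,\mathcal F)=\RG(\tilde U,\mathcal F)=\Omega^j_{\tilde U}$.

(b) We compute inside $\Omega^j_E$, which contains $\Omega^j_{\tilde U}$. Let $\bar B$ be the image of $B_U$ in $E$. By Remark~\ref{trace} we have $\Delta\tilde U\subset\bar B$ and $\Delta\,d\bar B\subset\bar B\,\Omega^1_U$. For $z\in\tilde U$ it follows that
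\[
\Delta^3dz=\Delta^2d(\Delta z)-(\Delta z)\,\Delta\,d\Delta\ \in\ \bar B\,\Omega^1_U.
\]
Hence $\Delta^{3j+1}z_0\,dz_1\wedge\dots\wedge dz_j\in\bar B\,\Omega^j_U$ for all $z_0,\dots,z_j\in\tilde U$.

(c) For $b\in B$ the image of $\Tr(\Delta b)$ in $F$ is $\Tr_{E/F}(\Delta b)$. To see this, base change to the henselisation $S^h$ of $S$ at the kernel of $S\to F$. There $B$ splits into a finite \'etale factor on which $\Delta$ is invertible and a factor whose Jacobson radical contains $\Delta$. The trace of an element of that radical lies in the maximal ideal of $S^h$, because its conjugates lie in the maximal ideal of the absolute integral closure of $S^h$.

Now let $\omega\in B\otimes_S\Omega^j_U$ map to zero in $\Omega^j_E=E\otimes_U\Omega^j_U$. Then $(\Tr\otimes1)(\Delta b_l\omega)$ vanishes in $\Omega^j_F$, hence in $\Omega^j_U$. So $\Delta^2\omega=\sum_la_l\otimes(\Tr\otimes1)(\Delta b_l\omega)=0$.
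\end{proof}

\begin{thm}\label{kuenneth}
For $k$-schemes $X$ and $Y$ of finite type, the exterior product
\[
\Hdg(X)\otimes\Hdg(Y)\longrightarrow\Hdg(X\times Y)
\]
is an equivalence of graded complexes.
\end{thm}
\begin{proof}
We may assume that $k$ is algebraically closed. Both sides are cdh-sheaves in each variable. Passing to stalks in $X$ and then in $Y$, we are reduced to showing that $V\otimes W$ is acyclic for all valuation rings $V$ and $W$. By Lemma~\ref{devissage}~(iii) we may assume that $V$ is the valuation ring of a valued function field. Put $D=D^j(V\otimes W)$. Since $V\otimes W$ is a domain with flat modules of differentials, $D$ has cohomology in non-negative degrees only.

Let $\epsilon>0$. By Theorem~\ref{main}, any given cohomology class of $D$ comes from $D^j(B\otimes W)$ for a model $B$ with $\delta(B)<\epsilon$. By Proposition~\ref{annihilation} it is killed by an element of $V$ of value at most $c(j)\,\delta(B)$.

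If the valuation is trivial or discrete, then $\delta(B)=0$ for small $\epsilon$, so that $D=0$. By passing to colimits, $\kappa\otimes W$ is acyclic for every field $\kappa$. In the remaining case we have shown that the cohomology of $D$ is killed by the maximal ideal $\m$ of $V$. As $\m$ is flat and idempotent, this gives $\m\otimes_VD=0$. By Lemma~\ref{devissage}~(ii),
\[
D\simeq D\otimes^{\mathrm L}_VV/\m\simeq D^j(V/\m\otimes W)=0.\qedhere
\]
\end{proof}

\begin{cor}\label{acyclic}
Let $A$ be a smooth $k$-algebra and let $V_1,\dots,V_n$ be valuation rings. Then $A\otimes V_1\otimes\dots\otimes V_n$ is acyclic.
\end{cor}
\begin{proof}
By Theorem~\ref{kuenneth} and passage to colimits, tensor products of acyclic rings are acyclic. The $V_i$ are acyclic by Proposition~\ref{polynomial}. For $A$ we may assume that $k$ is algebraically closed and that $A$ is a domain. Given a prime $\p$, regard $A$ as a model for the $\p$-adic order valuation. Then $\delta(A)=0$, so the element $\Delta$ of Lemma~\ref{projection} is not in $\p$. Proposition~\ref{annihilation} with $W=k$ gives $D^j(A)_\p=0$.
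\end{proof}

\begin{cor}
Let $C_n$ be the cdh-sheafification of derived crystalline cohomology over $\mathrm W_n(k)$. Then $C_n(X)\otimes^{\mathrm L}_{\mathrm W_n(k)}C_n(Y)\simeq C_n(X\times Y)$ for all $X$ and $Y$ of finite type.
\end{cor}
\begin{proof}
Sheafification commutes with colimits (Reminder~\ref{spectra}). Tensoring with $k$ reduces us to $n=1$, that is, to derived de Rham cohomology. Its conjugate filtration is exhaustive and multiplicative. By Reminder~\ref{valuation}, the graded pieces sheafify to the Frobenius twists of $\RG(-,\Omega^j)[-j]$. Now apply Theorem~\ref{kuenneth}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{K-theory of products of Zariski-Riemann spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thm}\label{k-regular}
Let $A$ be a filtered colimit of smooth $k$-algebras and let $V_1,\dots,V_n$ be valuation rings. Then $R=A\otimes V_1\otimes\dots\otimes V_n$ is K-regular.
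\end{thm}
\begin{proof}
We may assume that $A$ is smooth and that the fields $\Frac(V_i)$ are finitely generated. The cotangent complex of $R$ is a flat module, so $\HH_j(R)=\Omega^j_R$. By Corollary~\ref{acyclic} and \eqref{ss} we have $\HH(R)\simeq\Lc\HH(R)$. Hence $\NK(R)=0$ by Proposition~\ref{criterion}. The same holds with $A[t_1,\dots,t_m]$ in place of $A$.
\end{proof}

\begin{defin}
For $1\leq i\leq n$ let $X_i$ be a reduced separated $k$-scheme of finite type with a smooth dense open subscheme $U_i$. Let $X_i'$ run through the proper $X_i$-schemes which are isomorphic to $X_i$ over $U_i$ and in which $U_i$ is schematically dense. Their limit is $\skp{X_i}_{U_i}$ \cite[\S2]{Dah}. We put
\[
\mathcal X=\skp{X_1}_{U_1}\times\dots\times\skp{X_n}_{U_n}:=\lim\,(X_1'\times\dots\times X'_n)
\]
and $\K(\mathcal X\times\A^m):=\colim\K(X'_1\times\dots\times X'_n\times\A^m)$.
\end{defin}

\begin{cor}\label{zr-products}
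The map $\K(\mathcal X)\to\K(\mathcal X\times\A^m)$ is an equivalence for every $m$.
\end{cor}
\begin{proof}
The schemes $X'_1\times\dots\times X'_n$ all have the same dimension, so we can pass to the colimit in their Zariski descent spectral sequences \cite[10.3]{TT}. By continuity of sheaf cohomology \cite[ch.~0, 4.4.1]{FK}, it is enough to show that the local rings of $\mathcal X$ are K-regular. They are localisations of rings $O_1\otimes\dots\otimes O_n$, where $O_i$ is a local ring of $\skp{X_i}_{U_i}$, and K-regularity is stable under localisation \cite{Vor}.

Each $O=O_i$ is the preimage of a valuation ring $V\subset\kappa(x)$ in a local ring $\O_{U_i,x}$, and $\O_{U_i,x}=O[1/f]$ for a local equation $f$ of the boundary \cite[2.2.1]{Tem11}. The element $f$ is a non-zero-divisor in $O$ and in $V$, and $O/f^r=V/f^r$ for all $r$. This remains true after tensoring with any ring $R$. By excision for analytic isomorphisms \cite[1.3]{Wei80}, K-theory sends the square formed by $O\otimes R$, $V\otimes R$, $\O_{U_i,x}\otimes R$, and $\kappa(x)\otimes R$ to a cartesian square. Applying this to one factor after the other reduces us to Theorem~\ref{k-regular}.
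\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Almost finiteness on non-archimedean analytic spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{notation*}
Now $k$ is algebraically closed and complete for a non-trivial real valuation. We write $\m$ for the maximal ideal of $k^\circ$ and fix $0\neq\pi\in\m$. Let $X$ be a smooth $k$-variety, with Berkovich space $X^\an$ and adic space $X^\ad$. For proper $X$, the ringed space $(X^\ad,\O^+)$ is the Zariski-Riemann space of a formal model.
\end{notation*}

\begin{defin}
A $k^\circ$-module $M$ is \textbf{almost finitely generated} if for every $a\in\m$ the submodule $aM$ lies in a finitely generated submodule of $M$. We call $M$ \textbf{$\epsilon$-finite} if $aM$ is almost finitely generated whenever $v(a)>\epsilon$.
\end{defin}

Every ideal of $k^\circ$ is almost finitely generated. Hence the almost finitely generated modules are closed under subquotients and extensions. It follows that $\epsilon$-finite modules are closed under subquotients and finite sums, and that an extension of an $\epsilon$-finite by an $\epsilon'$-finite module is $(\epsilon+\epsilon')$-finite. A module that is $\epsilon$-finite for all $\epsilon>0$ is almost finitely generated.

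\begin{reminder}\label{vdp}
On a Berkovich space let $\O^{<1}\subset\O$ be the sheaf of functions of absolute value less than one, and put $\mathcal Q=\O^{<1}/\pi\O^{<1}$. Its stalks depend only on the completed residue fields, so its formation commutes with restriction to affinoid domains. It corresponds to the overconvergent sheaf $\m\otimes_{k^\circ}\O^+/\pi$ on the adic space, and the two have the same cohomology \cite{dJvdP}. For the closed unit polydisc $\mathbf D$, van der Put's theorem \cite[3.15]{vdP} gives $\Ho^i(\mathbf D,\mathcal Q)=0$ for $i>0$, and it shows that $\m\,k^\circ\skp{x_1,\dots,x_d}$ surjects onto $\Ho^0(\mathbf D,\mathcal Q)$.
\end{reminder}

\begin{lemma}\label{local}
Let $N$ be an open neighbourhood of $\xi\in X^\an$ and let $\epsilon>0$. There is an open neighbourhood $N'\subset N$ of $\xi$ such that the image of $\Ho^i(N,\mathcal Q)\to\Ho^i(N',\mathcal Q)$ is $\epsilon$-finite for every $i$.
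\end{lemma}
\begin{proof}
\emph{Step 1.} Assume that $\xi$ lies over the generic point of $X$, so that it defines a valuation ring $V$ of $k(X)$. There are an affine open $X_0\subset X$ and functions $f_1,\dots,f_s$ on $X_0$ with $|f_i(\xi)|<1$ and $\{|f_1|\leq1,\dots,|f_s|\leq1\}\subset N$. Choose $0\neq\lambda\in\m$ with all $f_i/\lambda\in V$. By Theorem~\ref{main} there is a model $B=k^\circ[y_1,\dots,y_n]$ with $\delta(B)<\epsilon$, with $f_i/\lambda\in B$, and with $\O(X_0)\subset B[1/\pi]$.

Replace the $y_i$ by $\mu y_i$, where $\mu\in\m$ has very small value. The new model still contains the $f_i$. It still satisfies $\delta(B)<\epsilon$, because clearing denominators in a fixed set of relations multiplies a Jacobian minor by a fixed power of $\mu$. Now $|y_i(\xi)|<1$. So the affinoid domain $Y=\{|y_1|\leq1,\dots,|y_n|\leq1\}$ in $\Spec(B[1/\pi])^\an$ is a neighbourhood of $\xi$. It maps into $N$, and this map is a local isomorphism at $\xi$. Choose $S$, $\theta$, and $\Delta$ as in Lemma~\ref{projection}.

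\emph{Step 2.} In general, $\xi$ lies over the generic point of a smooth locally closed subvariety $Z$. Near this point, $X$ and $Z\times\A^c$ have a common \'etale neighbourhood of $Z$. An \'etale map which is bijective on the completed residue field at a point is a local isomorphism there \cite[3.4.1]{Ber}. So we may assume that $X=Z\times\A^c$ and $\xi\in Z^\an\times\{0\}$. Apply Step~1 to $Z$ and take the product with a small closed polydisc. This adjoins $c$ variables to $B$ and to $S$, which we include among the $y_i$, and it does not change $\theta$ and $\Delta$.

\emph{Step 3.} By Lemma~\ref{projection}~(i) the $\pi$-adic completion $\hat B$ is finite over $\hat S$. Thus we obtain a finite map $q\colon Y\to\mathbf D$ to a polydisc. The affinoid $Y$ is reduced and equidimensional, of the same dimension as $\mathbf D$, and $q$ is generically \'etale on each component. Since $\mathbf D$ is normal, there is a trace $q_*\O\to\O$, and it does not increase supremum norms \cite[3.8.1/7]{BGR}. As $q_*$ is exact, it induces a map $\Tr\colon q_*\mathcal Q\to\mathcal Q$. By Remark~\ref{trace} we have $\Delta f=\sum_la_l\Tr(b_lf)$ on $q_*\mathcal Q$. Reminder~\ref{vdp} now shows that $\Delta$ kills $\Ho^i(Y,\mathcal Q)$ for $i>0$, and that $\Delta\Ho^0(Y,\mathcal Q)$ lies in the image of $\m\hat B$.

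Choose an open neighbourhood $N'$ of $\xi$ in $Y$ which maps isomorphically onto an open subset of $N$, and on which $v(\Delta)<\epsilon$ and all $|y_i|\leq\rho$ for some $\rho<1$. Let $a\in k^\circ$ with $v(a)>\epsilon$. Then $|a/\Delta|\leq1$ on $N'$. So $a$ kills the image of $\Ho^i(Y,\mathcal Q)$ in $\Ho^i(N',\mathcal Q)$ for $i>0$. For $i=0$, the image multiplied by $a$ lies in the image of $(a/\Delta)\,\m\hat B$. All but finitely many monomials in the $y_i$ have absolute value less than $|\pi|$ on $N'$. So the latter image is a quotient of a finite sum of copies of $\m$, and it is almost finitely generated.
\end{proof}

The passage from local to global follows Wilder's argument for the finiteness of the cohomology of locally connected compact spaces.

\begin{thm}\label{finiteness}
If $X$ is smooth and proper, then $\Ho^i(X^\ad,\O^+/\pi)$ is almost finitely generated for every $i$.
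\end{thm}
\begin{proof}
By Reminder~\ref{vdp} we may consider $H=\Ho^i(X^\an,\mathcal Q)$ instead. Fix $\epsilon>0$. A finite open cover $\mathcal U=(U_\alpha)$ of the compact Hausdorff space $X^\an$ gives a spectral sequence
\[
E_1^{a,b}(\mathcal U)=\bigoplus\Ho^b(U_{\alpha_0}\cap\dots\cap U_{\alpha_a},\mathcal Q)\Longrightarrow\Ho^{a+b}(X^\an,\mathcal Q).
\]
We claim that $\mathcal U$ has a finite refinement $\mathcal U'$ such that all the maps $E_1^{a,b}(\mathcal U)\to E_1^{a,b}(\mathcal U')$ have $\epsilon$-finite image.

Choose closed sets $F_\alpha\subset U_\alpha$ whose interiors cover $X^\an$. For a point $\xi$ let $N_\xi$ be the intersection of the $U_\alpha$ containing $\xi$. Choose $N'_\xi\subset N_\xi$ as in Lemma~\ref{local}, disjoint from all $F_\alpha$ not containing $\xi$. Let $\mathcal U'$ be a finite open cover each of whose members $U'_\gamma$ lies in some $N'_\xi$ and in some $F_{\alpha(\gamma)}$. Suppose that $U'_{\gamma_0}\cap\dots\cap U'_{\gamma_a}$ is non-empty and that $U'_{\gamma_0}\subset N'_\xi$. Then every $F_{\alpha(\gamma_l)}$ meets $N'_\xi$, hence contains $\xi$. Therefore
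\[
U'_{\gamma_0}\cap\dots\cap U'_{\gamma_a}\subset N'_\xi\subset N_\xi\subset U_{\alpha(\gamma_0)}\cap\dots\cap U_{\alpha(\gamma_a)},
\]
which proves the claim.

Choose successive refinements $\mathcal U_0,\dots,\mathcal U_{i+1}$ of this kind, and let $\mathrm{Fil}_s^\bullet$ be the decreasing filtration of $H$ defined by $\mathcal U_s$. The image of $\mathrm{Fil}^s_s$ in $\mathrm{Fil}^s_{s+1}/\mathrm{Fil}^{s+1}_{s+1}$ is a subquotient of the image of the map on $E_1^{s,i-s}$, so it is $\epsilon$-finite. Hence the submodules $H_s=\mathrm{Fil}^0_0\cap\dots\cap\mathrm{Fil}^s_s$ have $\epsilon$-finite successive quotients. Since $H_0=H$ and $H_{i+1}=0$, the module $H$ is $(i+1)\epsilon$-finite. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Cdh-sheaves and K-regularity}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here $k$ is a perfect field of characteristic $p>0$, and $\HH$ denotes Hochschild homology over $k$.

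\begin{reminder}\label{valuation}
For a valuation ring $U$ over $k$, of any rank, the cotangent complex $\mathrm L_{U/k}$ is a flat module in degree zero \cite[6.5.8, 6.5.21]{GR}. Hence all $\Omega^j_U$ are torsion-free and $\HH_j(U)=\Omega^j_U$. Valuation rings are K-regular \cite[3.3]{KM}.
\end{reminder}

\begin{reminder}\label{cdh}
We use the following facts from \cite[\S2]{EHIK}.
\begin{enumerate}
\item The functor $\RG(-,\Omega^j)$ commutes with filtered colimits of rings, is insensitive to nilpotents, and satisfies descent for abstract blow-ups.
\item Henselian valuation rings form a conservative family of points for cdh-sheaves of abelian groups. In particular, $\RG(U,\Omega^j)=\Omega^j_U$ for such a ring $U$.
\item The cdh-cohomological dimension of a ring is at most its valuative dimension.
\end{enumerate}
Localisations of a henselian valuation ring, its quotients by prime ideals, and its normalisations in finite field extensions are again henselian valuation rings. By (ii) it follows that $\RG(-,\Omega^j)$ commutes with localisations and with algebraic extensions of $k$.
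\end{reminder}

\begin{reminder}\label{spectra}
Let $\Lc$ denote cdh-sheafification of presheaves of spectra on $k$-schemes of finite type. The sheaf condition asks that certain squares be cartesian, so sheaves are closed under colimits. Equivalences of sheaves are detected on henselian valuation rings of finite transcendence degree. We evaluate presheaves on an arbitrary ring by taking the colimit over its finitely generated subalgebras. Call a ring $R$ \emph{bounded} if it is a filtered union of finitely generated subalgebras of bounded dimension. For such $R$, Reminder~\ref{valuation} gives a convergent spectral sequence
\begin{equation}\label{ss}
E_2^{i,j}=\Ho^i_\cdh(R,\Omega^j)\Longrightarrow\pi_{j-i}\Lc\HH(R).
\end{equation}
\end{reminder}

The following criterion is a characteristic $p$ analogue of one by Corti\~nas-Haesemeyer-Weibel \cite{CHW}. Recovering $\THH$ as the cofibre of a Verschiebung is an idea from the theory of topological Cartier modules \cite{AN}.

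\begin{prop}\label{criterion}
Let $R$ be a bounded $k$-algebra. Then $\NK(R)=0$ if and only if the map $\HH(R)\to\Lc\HH(R)$ is an equivalence.
\end{prop}
\begin{proof}
The forgetful functor from cyclotomic spectra to spectra is exact and conservative and preserves colimits \cite[II.1.7]{NS}. So $\THH$ can be sheafified in cyclotomic spectra. Put $T=\fib(\THH\to\Lc\THH)$. The spectrum $T(X)$ is $(-\dim X-1)$-connective, so $T(R)$ is bounded below. By B\"okstedt periodicity there is a cofibre sequence $\Sigma^2\THH\to\THH\to\HH$. Hence the condition on $\HH$ is equivalent to $T(R)=0$.

We have $\THH(\mathbf S[t])=\mathbf S\oplus M$, where
\[
M=\Sigma^\infty_+\mathcal L_{>0}S^1\simeq\bigoplus_{n\geq1}\Sigma^\infty_+(S^1/C_n)
\]
is the suspension spectrum of the space of free loops of positive degree on the circle. Its Frobenius maps are given by iterating loops \cite[IV.3]{NS}. Put $\Phi(-)=\TC(-\otimes M)/p$, so that $\Phi(\THH)=\NTC/p$. The functor $\TC/p$ commutes with colimits of cyclotomic spectra that are uniformly bounded below \cite[2.7]{CMM}. Consequently $\Phi(T)$ vanishes on henselian valuation rings of finite transcendence degree. As $\Phi(\Lc\THH)$ is a cdh-sheaf, we get
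\[
\Phi(T)\simeq\fib(\NTC/p\to\Lc\NTC/p).
\]
The fibre of $\K\to\TC$ satisfies cdh-descent \cite[App.~A]{LT}, and $\Lc\NK=0$ by Reminder~\ref{valuation}. So the right-hand side is $\NK/p$. Since $R$ is bounded, we conclude that
\[
\NK(R)/p\simeq\TC(T(R)\otimes M)/p.
\]
The groups $\NK_*(R)$ are $p$-primary torsion \cite{Wei81}. Thus $T(R)=0$ implies $\NK(R)=0$.

Conversely, assume $\NK(R)=0$. Composition with the $p$-fold covering $S^1\to S^1$ exhibits $\mathcal L_{>0}S^1$ as a $C_p$-torsor over the space of loops of positive degree divisible by $p$. The deck transformations commute with rotation and iteration of loops. This gives a cofibre sequence of cyclotomic spectra
\[
M_{hC_p}\longrightarrow M\longrightarrow M',\qquad M'\simeq\bigoplus_{p\nmid n}\Sigma^\infty_+(S^1/C_n).
\]
The functor $\TC(T(R)\otimes-)/p$ vanishes on $M$, hence on $M_{hC_p}$, hence on $M'$. For $p\nmid n$ the map $S^1\to S^1/C_n$ is a $p$-local equivalence. So the circle action on $T(R)\otimes M'$ is induced from $\bigoplus_{p\nmid n}T(R)$. Its Tate constructions therefore vanish, and
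\[
\TC(T(R)\otimes M')\simeq(T(R)\otimes M')^{hS^1}\simeq\bigoplus_{p\nmid n}\Sigma T(R).
\]
Thus $T(R)/p=0$. Since $p$ acts by zero on the homotopy groups of $T(R)$, we get $T(R)=0$.
\end{proof}

\end{document}
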